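\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
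\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Sp}{\mathbf{Sp}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}

\title{A counterexample to Pixton's conjecture in cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Getzler studied a family of $2$-step nilpotent Lie algebras in connection with relations among tautological classes on moduli spaces of curves, and Sam calculated their homology. Pixton has proposed a complete list of such relations. We show that this list is incomplete in cohomology. For odd $a$, cusp forms of level $1$ and weight $2a+4$ give relations on $\Mbar_{2,2a}$ which do not follow from Pixton's. The first ones have codimension $9$ on $\Mbar_{2,14}$. They are residues of Eisenstein classes which originate in the cohomology of one of these Lie algebras. We deduce that the list is incomplete whenever $g \ge 2$ and $n \ge 14$, and on $\Mbar_g$ for large $g$. We also show that Pixton's conjecture for Chow rings is incompatible with conjectures of Voevodsky and of Beilinson and Bloch.
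\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces are stacks over $\bC$, and cohomology and Chow groups have rational coefficients. Given a symplectic vector space $V$ and a vector space $E$, the symplectic form makes
\[
\fH_V(E) = (E \otimes V) \oplus \Sym^2(E)
\]
into a $2$-step nilpotent Lie algebra. Getzler \cite{getzler} began the calculation of its homology and Sam \cite{sam} finished it. Getzler's interest came from the moduli of curves. This homology is related to the Leray spectral sequence of $\cM_{g,n} \to \cM_g$, and when $\dim V = 2$, the summand $\Sym^4(E)$ of $\rH_3$ accounts for his relation on $\Mbar_{1,4}$ \cite{getzler-rel}.

The problem behind that calculation is to find all such relations, and Pixton \cite{pixton} has conjectured an answer. Theorem~\ref{thm:main} shows that his answer is incomplete in cohomology. We need some definitions to state it.

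For a stable graph $\Gamma$ of genus $g$ with $n$ legs, let $\Mbar_\Gamma$ be the product of the moduli spaces attached to its vertices, and let $\xi_\Gamma \colon \Mbar_\Gamma \to \Mbar_{g,n}$ be the gluing map. The {\bf strata algebra} $S_{g,n}$ has a basis of isomorphism classes of pairs $[\Gamma, \gamma]$, where $\gamma$ is a monomial in the $\kappa$ and $\psi$ classes of the vertices (see \cite[Appendix A]{GP} and \cite{PPZ}). The degree of $[\Gamma,\gamma]$ is $\deg \gamma$ plus the number of edges. Sending $[\Gamma,\gamma]$ to $\xi_{\Gamma *}\gamma$ gives maps to the Chow ring and to cohomology. Their images are the tautological rings $\rR^*(\Mbar_{g,n})$ and $\RH^*(\Mbar_{g,n})$. Choosing an element of the strata algebra at each vertex of a graph gives an element of $S_{g,n}$ by insertion.

\begin{definition}
A {\bf relation} is an element of the kernel of $S_{g,n} \to \rH^*(\Mbar_{g,n})$. Take a graph with at least one edge, and insert a relation at one vertex and arbitrary elements at the others. Linear combinations of the resulting elements are {\bf induced relations}.
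\end{definition}

Pixton defines explicit elements $\cR(g,n,d;\sigma, a_1, \dots, a_n) \in S^d_{g,n}$, which we call {\bf basic}. Here $\sigma$ is a partition and the $a_i$ are nonnegative integers, subject to some congruences and an inequality. The space $P_{g,n}$ of {\bf Pixton's relations} is spanned by the basic elements and by their insertions at one vertex of a graph, with arbitrary elements at the other vertices. We will not need the formulas, only the following properties.
\begin{enumerate}
\item[(P1)] The parameters of a basic element satisfy $a_1 + \cdots + a_n \le 3d$, and permuting the markings permutes $a_1, \dots, a_n$ \cite{pixton}.
\item[(P2)] The elements of $P_{g,n}$ vanish in cohomology \cite{PPZ} and in the Chow ring \cite{janda}.
\item[(P3)] The $P_{g,n}$ are ideals, and they are preserved by pushforward and pullback along gluing and forgetful maps \cite{pixton}.
\end{enumerate}
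Put $Q_{g,n} = S_{g,n}/P_{g,n}$. There are surjections
\begin{equation} \label{eqn:surj}
Q_{g,n} \to \rR^*(\Mbar_{g,n}) \to \RH^*(\Mbar_{g,n}).
\end{equation}
Pixton's conjecture for Chow rings says that the first map is an isomorphism. Its cohomological form says that the composite is an isomorphism. See \cite{calculus, CLS} for discussion and evidence. Both forms hold in genus $0$ and $1$, by \cite{keel} and \cite{petersen1}. Let $N_{g,n}$ be the kernel of the composite.

Write $s_k$ for the dimension of the space of cusp forms of weight $k$ for $\SL_2(\bZ)$. Write $[2^a]$ for the irreducible representation of the symmetric group $\fS_{2a}$ whose Young diagram has $a$ rows of length $2$.

\begin{theorem} \label{thm:main}
Let $a \ge 7$ be odd. Then $N^{a+2}_{2,2a}$ contains at least $s_{2a+4}$ copies of $[2^a]$. They are represented by linear combinations of boundary strata whose graphs have a nonseparating edge. In particular, the cohomological form of Pixton's conjecture is false.
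\end{theorem}

\begin{theorem} \label{thm:all}
We have $N_{g,n} \ne 0$ if $g \ge 2$ and $n \ge 14$. If $g$ is sufficiently large, then $N_{g,n} \ne 0$ for all $n \ge 0$.
\end{theorem}

Theorem~\ref{thm:main} is proved in \S\ref{sec:proof1}. We take a class on $\cM^\ct_{2,2a}$ whose weight exceeds its degree by $1$, and form its residue along the boundary. The main step is to show that the resulting relation is not induced. The action of the symmetric group then shows that the basic elements cannot account for it either. Theorem~\ref{thm:all} is deduced in \S\ref{sec:proof2}. In \S\ref{sec:complements} we show that the conjecture for Chow rings is false if one assumes either Voevodsky's nilpotence conjecture or the Beilinson--Bloch conjecture on Abel--Jacobi maps.

\begin{remark}
(1) The closest earlier work is that of Petersen and Tommasi \cite{PT} and Petersen \cite{petersen3}. They used the local systems $\bV_{a,a}$ on the moduli space of abelian surfaces, with $a$ even, to disprove the Gorenstein conjectures in genus $2$. The idea of studying tautological classes through these local systems is theirs, and the use of weights to find relations is Getzler's. The Eisenstein classes that we use, with $a$ odd, are known from the work of Harder \cite{harder1, harder2} and Petersen \cite{petersen2}. Our contribution is to show that their residues are not among Pixton's relations.

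(2) We do not decide which of the two maps in \eqref{eqn:surj} fails to be injective for $\Mbar_{2,14}$, and our counterexamples for Chow rings are conditional. We also do not claim that $14$ is the least possible number of markings.
\end{remark}

\begin{example} \label{eg:first}
We have $s_{18} = s_{22} = s_{26} = 1$ and $s_{30} = 2$. The cusp form $\Delta E_6$ of weight $18$ gives a space of relations in $\rH^{18}(\Mbar_{2,14})$ which has dimension $\dim [2^7] = 429$ and meets $P_{2,14}$ only in $0$. The next cases of Theorem~\ref{thm:main} have codimensions $11$, $13$, $15$ on $\Mbar_{2,18}$, $\Mbar_{2,22}$, $\Mbar_{2,26}$.
\end{example}

\section{Proof of Theorem~\ref{thm:main} via Eisenstein cohomology} \label{sec:proof1}

Throughout this section, $a \ge 7$ is odd and
\[
n = 2a, \qquad d = a+2, \qquad \text{so that} \quad 2d-1 = n+3.
\]
Let $\cM^\ct_{2,n}$ be the space of curves of compact type, and let $U = \cM^\rt_{2,n}$ be the space of curves with rational tails. Let $X_m$ be the $m$th fiber power of the universal curve over $\cM_2$. Contracting the tails gives a proper birational map $\rho \colon U \to X_n$.

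We produce the class in \S\ref{sec:kostant} and construct a projector which detects it in \S\ref{sec:projector}. Residues are treated in \S\ref{sec:weights} and the basic elements in \S\ref{sec:symmetric}.

\subsection{Kostant's theorem and Eisenstein classes} \label{sec:kostant}

Let $\cX \to \cA_2$ be the universal principally polarized abelian surface, and let $\bV$ be the local system given by $\rH^1$ of the fibers. Let $\bV_{a,a} \subset \bV^{\otimes n}$ be the local system attached to the representation of $\Sp_4$ with highest weight $(a,a)$. It is pure of weight $n$. We use the same notation on the open substack $\cM_2 \subset \cA_2$.

\begin{theorem}[{Harder, Petersen \cite[Theorem 2.1]{petersen2}}] \label{thm:eisenstein}
For odd $a$, the semisimplification of the mixed Hodge structure $\rH^3_c(\cA_2; \bV_{a,a})$ contains $s_{2a+4}$ copies of $\bQ(-a-1)$.
\end{theorem}

Poincar\'e duality takes weight $w$ in $\rH^3_c$ to weight $4a+6-w$ in $\rH^3$. Hence
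\begin{equation} \label{eqn:dimW}
\dim \gr^W_{2d} \rH^3(\cA_2; \bV_{a,a}) \ge s_{2a+4}.
\end{equation}

\begin{remark}
Here is the origin of these classes; we will only use the statement above. The two maximal parabolic subalgebras of $\mathfrak{sp}_4$ have nilradicals $\fH_V(E)$, with $(\dim V, \dim E) = (2,1)$ and $(0,2)$. For the second one, Kostant's theorem shows that the second cohomology group with coefficients in the representation $(a,a)$ is $\Sym^{2a+2}$ as an $\SL(E)$-module, and it sits in weight $2a+4$. Applying $\rH^1(\GL_2(\bZ); -)$ gives a class of degree $3$ on the boundary of $\cA_2$ for each eigenform $f$ of weight $2a+4$. The obstruction to extending it to $\cA_2$ is a pole of an Eisenstein series, whose residue is a multiple of $L(f,a+2)$. For odd $a$, the functional equation forces this value to vanish.

For $a=7$, one can also see the class in the Euler characteristic predicted by the point counts of Faber and van der Geer \cite{FG}, which is $e_c(\cA_2; \bV_{7,7}) = -1 - \bL^8 - S[18]$.
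\end{remark}

Let $C$ be a smooth curve of genus $2$. By Weyl's construction, the representation $(a,a)$ does not occur in $\rH^*(C^m)$ for $m<n$. Its isotypic component in $\rH^*(C^n)$ is the traceless part of $\rH^1(C)^{\otimes n}$ of type $(a,a)$, and the multiplicity space is $[2^a]$. The diagram is transposed because $\rH^1(C)$ has odd degree. Put
\[
\Xi = \rH^3(\cA_2; \bV_{a,a}) \otimes [2^a].
\]
The Leray spectral sequence of the smooth projective map $X_n \to \cM_2$ degenerates. Since the coarse space of $\cM_2$ is affine of dimension $3$, local systems on $\cM_2$ have no cohomology above degree $3$. So the last step of the Leray filtration of $\rH^{n+3}(X_n)$ contains the subspace
\[
L = \rH^3(\cM_2; \bV_{a,a}) \otimes [2^a].
\]

\begin{lemma} \label{lem:theta}
There are $\fS_n$-equivariant morphisms of mixed Hodge structures
\[
\theta \colon \Xi \to \rH^{n+3}(\cM^\ct_{2,n}), \qquad \theta' \colon \Xi \to \rH^{n+3}(X_n)
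\]
such that $\theta|_U = \rho^* \theta'$, and $\theta'$ is injective with image in $L$.
\end{lemma}

\begin{proof}
Let $f \colon \cX^n \to \cA_2$ be the $n$th fiber power. Multiplication by $2$ acts on $\rR^j f_* \bQ$ by $2^j$. So its $2^n$-eigenspace in $\rH^{n+3}(\cX^n)$ is $\rH^3(\cA_2; \rR^n f_*\bQ)$, and this eigenspace lies in the third step of the Leray filtration. It contains $\Xi$ as a mixed Hodge substructure.

The map $(C,x) \mapsto \omega_C(-2x)$ from $\cM_{2,1}$ to $\cX$ extends to $\cM^\ct_{2,1}$, by twisting the line bundle so that it has degree $0$ on each component. Using each marking in turn, we get an equivariant map $\cM^\ct_{2,n} \to \cX^n$ whose restriction to $U$ factors through $\rho$. Define $\theta$ and $\theta'$ by pullback. On a fiber, $x \mapsto \omega_C(-2x)$ induces multiplication by $-2$ on $\rH^1$. Hence $\theta'$ is a nonzero multiple of the restriction map $\Xi \to L$.

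It remains to show that restriction is injective. The complement $D = \cA_2 \setminus \cM_2$ is the smooth divisor $[(\cA_1 \times \cA_1)/\fS_2]$. By the Gysin sequence, it suffices to show that $\rH^1(D; \bV_{a,a}) = 0$. The restriction of $(a,a)$ to $\SL_2 \times \SL_2$ is $\bigoplus_{k=0}^a \Sym^k \boxtimes \Sym^k$. We have $\rH^0(\SL_2(\bZ); \Sym^k) = 0$ for $k>0$ and $\rH^1(\SL_2(\bZ); \bQ) = 0$, so the K\"unneth formula gives the vanishing.
\end{proof}

\subsection{A tautological projector} \label{sec:projector}

The fiber of $\cM^\rt_{2,m} \to \cM_2$ over $C$ is the Fulton--MacPherson compactification $C[m]$ of the configuration space $\Conf_m(C)$. We use the following result of Tavakol \cite{tavakol1, tavakol2}; see also \cite{petersen3}.

\begin{theorem}[Tavakol] \label{thm:tavakol}
For all $m$, restriction to a fiber gives isomorphisms
\[
\RH^*(\cM^\rt_{2,m}) \cong \rH^*(C[m])^{\Sp_4}, \qquad \RH^*(X_m) \cong \rH^*(C^m)^{\Sp_4}.
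\]
\end{theorem}

Here $\RH^*(X_m)$ is generated by the diagonals and the relative canonical classes. The second isomorphism follows from the first: pullback to $\cM^\rt_{2,m}$ is injective, and surjectivity is the first fundamental theorem of invariant theory.

\begin{lemma} \label{lem:projector}
There is a morphism of mixed Hodge structures $\Pi \colon \rH^{n+3}(U) \to \rH^{n+3}(X_n)$ such that $\Pi \rho^*$ is the identity on $L$, and $\Pi$ kills the image of the Gysin map of every boundary divisor of $U$.
\end{lemma}

\begin{proof}
The projector of $\rH^*(C^n)$ onto its $(a,a)$-isotypic component is an invariant class in $\rH^{2n}(C^n \times C^n)$. By Theorem~\ref{thm:tavakol}, it is the restriction of a tautological class $\pi$ on $X_{2n} = X_n \times_{\cM_2} X_n$. Set
\[
\pi_*(x) = p_{2*}(\pi \cdot p_1^* x), \qquad \Pi = \pi_* \circ \rho_*.
\]
The operator $\pi_*$ preserves the Leray filtration and acts on its graded pieces through the fiberwise projector. Since $L$ lies in the last step, $\pi_*$ is the identity on $L$. Also $\rho_*\rho^* = 1$. This proves the first claim.

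Each boundary divisor of $U$ is mapped by $\rho$ into the image of a diagonal embedding $\delta \colon X_{n-1} \to X_n$. So it is enough to prove that $\pi_* \delta_* = 0$. This composite is the action of the tautological class $(\delta \times 1)^*\pi$ on $X_{2n-1}$. On a fiber, this class is an equivariant map from $\rH^*(C^{n-1})$ to the $(a,a)$-isotypic component of $\rH^*(C^n)$, so it is zero there. By Theorem~\ref{thm:tavakol}, it is zero in $\rH^*(X_{2n-1})$.
\end{proof}

\subsection{Weight complexes} \label{sec:weights}

The weight-graded cohomology of the complement of a normal crossings divisor in a smooth proper stack is computed by a complex whose terms are the cohomology groups of the normalized strata, and whose differentials are Gysin maps \cite[\S 3.2]{deligne}. We need the part of weight $2d$ in three cases. Tate twists are omitted.

For $p \ge 0$, define
\[
K_p = \bigoplus_\Gamma \Big( \rH^{2d-2p}(\Mbar_\Gamma) \otimes \det \bQ^{e(\Gamma)} \Big)_{\Aut \Gamma},
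\]
where $\Gamma$ runs over the stable graphs of genus $2$ with $n$ legs and $p$ edges, and $e(\Gamma)$ is the set of edges. The differential $\partial \colon K_p \to K_{p-1}$ is the alternating sum of the pushforwards obtained by contracting one edge. Call an element of $K_p$ {\bf tautological} if it is a sum of tensor products of tautological classes.

A {\bf tail edge} is a separating edge with one side of total genus $0$. Let $K_{p,s} \subset K_{p+s}$ be the sum over graphs with $p$ tail edges and $s$ other edges. Then $\partial = \partial' + \partial''$, where $\partial'$ lowers $p$ and $\partial''$ lowers $s$. A graph $T$ having only tail edges is a tree with a vertex of genus $2$. It determines a closed stratum $U_T \subset U$, which is the product of some $\cM^\rt_{2,m}$ with spaces $\Mbar_{0,k}$. Let $C_T$ be the fiber of $U_T$ over $C \in \cM_2$. The three cases are as follows.

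\begin{enumerate}
\item[(W1)] The graphs having only nonseparating edges span a subcomplex $K^\ct \subset K_{0,\bullet}$, and
\[
\rH_1(K^\ct) = \gr^W_{2d}\rH^{2d-1}(\cM^\ct_{2,n}), \qquad K^\ct_1 = \rH^{2d-2}(\Mbar_{1,n+2})_{\fS_2}.
\]

\item[(W2)] The complement of $U_T$ in $\Mbar_T$ is a normal crossings divisor whose strata are obtained by adding edges which are not tail edges. Hence
\[
\rH_s(K_{p,\bullet}, \partial'') = \bigoplus_{|e(T)| = p} \gr^W_{2d-2p} \rH^{2d-2p-s}(U_T).
\]
For $s=0$ the identification is given by restriction to $U_T$. The map $\partial'$ induces the alternating sum of the Gysin maps between the $U_T$. The inclusion $K^\ct \subset K_{0,\bullet}$ induces restriction from $\cM^\ct_{2,n}$ to $U$.

\item[(W3)] Put $F_p = \bigoplus_{|e(T)| = p} \rH^{2d-2p}(C_T)$. This is a complex of $\Sp_4$-modules with
\[
\rH_p(F) = \gr^W_{2d} \rH^{2d-p}(\Conf_n(C)).
\]
Restriction to fibers is a map of complexes $(K_{\bullet,0}, \partial') \to F$ which kills the image of $\partial''$.
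\end{enumerate}

The compatibilities in (W2) are dual to the functoriality of the weight spectral sequence for compactly supported cohomology.

Let $S^{\partial} \subset S^d_{2,n}$ be the span of the $[\Gamma,\gamma]$ for which $\Gamma$ has an edge. Let $B \subset K_1$ be the image under $\partial$ of the tautological elements of $K_2$. Given $[\Gamma,\gamma] \in S^\partial$ and an edge $e$ of $\Gamma$, contract all of the other edges and push $\gamma$ forward. This gives an element $\varphi_e[\Gamma,\gamma] \in K_1$.

\begin{lemma} \label{lem:phi}
The class of $\varphi_e[\Gamma,\gamma]$ modulo $B$ does not depend on $e$. The resulting linear map $\varphi \colon S^\partial \to K_1/B$ kills the induced relations.
\end{lemma}

\begin{proof}
Given $e \ne e'$, contract all edges other than these two and push $\gamma$ forward. With the orientation $e \wedge e'$, this is a tautological element of $K_2$ whose boundary is $\pm(\varphi_e - \varphi_{e'})[\Gamma,\gamma]$.

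Now consider an insertion into a graph $\Gamma$, with a relation at one vertex. Fix an edge $e$ of $\Gamma$ and use it to evaluate $\varphi$ on every term. The result is the pushforward of the class of the inserted tensor in $\rH^*(\Mbar_\Gamma)$, and this class is zero.
\end{proof}

\begin{proposition} \label{prop:key}
Let $\alpha \in K_{0,1} \cap B$. Then the class of $\alpha$ in $\gr^W_{2d}\rH^{2d-1}(U)$ is a sum of Gysin images from boundary divisors of $U$.
\end{proposition}

\begin{proof}
Write $\alpha = \partial\beta$, where $\beta = \beta_{2,0} + \beta_{1,1} + \beta_{0,2}$ is tautological. Comparing components gives
\begin{equation} \label{eqn:components}
\partial'\beta_{2,0} + \partial''\beta_{1,1} = 0, \qquad \partial'\beta_{1,1} + \partial''\beta_{0,2} = \alpha.
\end{equation}
These equations remain true if we change $\beta$ by a boundary. We use this to remove $\beta_{2,0}$.

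By the first equation and (W3), $\beta_{2,0}$ restricts to an $\Sp_4$-invariant cycle in $F_2$. The space $\Conf_n(C)$ is an iterated fiber bundle over $C$ with $n-1$ successive fibers, each of which is a punctured surface. So it has no cohomology above degree $n+1$. Since $2d-2 = n+2$, we get $\rH_2(F) = 0$. By semisimplicity, our cycle is the boundary of an invariant element of $F_3$. By Theorem~\ref{thm:tavakol} and the K\"unneth formula, that element is the restriction of a tautological $\gamma \in K_{3,0}$.

Replace $\beta$ by $\beta - \partial\gamma$. Now $\beta_{2,0}$ is tautological and vanishes on each $C_T$. By Theorem~\ref{thm:tavakol}, it vanishes on each $U_T$. By (W2) with $s=0$, we have $\beta_{2,0} = \partial''\gamma'$ for some $\gamma' \in K_{2,1}$. Replacing $\beta$ by $\beta - \partial\gamma'$, we may assume that $\beta_{2,0} = 0$.

The first equation in \eqref{eqn:components} now says that $\beta_{1,1}$ is a $\partial''$-cycle. By (W2), it defines classes in $\gr^W_{2d-2}\rH^{2d-3}(U_T)$ for the trees $T$ with one edge. The second equation says that the sum of their Gysin images is the class of $\alpha$.
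\end{proof}

\subsection{The action of the symmetric group} \label{sec:symmetric}

\begin{lemma} \label{lem:basic}
The representation $[2^a]$ does not occur in the span of the basic elements of $S^d_{2,n}$. Hence every element of the $[2^a]$-isotypic component of $P^d_{2,n}$ is an induced relation.
\end{lemma}

\begin{proof}
Fix $\sigma$ and the multiset $\{a_1, \dots, a_n\}$. By (P1), the corresponding basic elements span a quotient of the permutation module on the rearrangements of $(a_1, \dots, a_n)$. By Young's rule, this module contains $[2^a]$ only if there is a semistandard tableau of shape $(2^a)$ whose entries are $a_1, \dots, a_n$. Each of its two columns would consist of $a$ distinct nonnegative integers, so
\[
a(a-1) \le a_1 + \cdots + a_n \le 3d = 3a+6.
\]
This is false for $a \ge 7$.

By definition and (P2), $P^d_{2,n}$ is the sum of the span of the basic elements and an $\fS_n$-stable space of induced relations. Projecting to the isotypic component gives the second statement.
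\end{proof}

\subsection{The proof}

Put $\Xi_0 = \gr^W_{2d}\Xi$. By \eqref{eqn:dimW}, this is a sum of at least $s_{2a+4}$ copies of $[2^a]$. By Lemma~\ref{lem:theta} and (W1), we have an equivariant map $\Xi_0 \to \rH_1(K^\ct)$. Lift it to an equivariant map $x \mapsto \alpha(x)$ into the cycles of $K^\ct_1$.

The even cohomology of $\Mbar_{1,n+2}$ is spanned by classes of boundary strata \cite{petersen1}. So we can lift $\alpha(x)$, linearly and equivariantly in $x$, to a linear combination of strata in $S^{d-1}_{1,n+2}$. Insert this combination into the graph with one vertex and one loop, and call the result $r(x) \in S^\partial$. Its cohomology class is $\partial\alpha(x) = 0$, so $r(x)$ is a relation. Evaluating $\varphi$ with the loop gives $\varphi(r(x)) = \alpha(x)$ modulo $B$.

Suppose that $r(x) \in P_{2,n}$. Since $r(x)$ is $[2^a]$-isotypic, it is an induced relation by Lemma~\ref{lem:basic}. So $\alpha(x) \in B$ by Lemma~\ref{lem:phi}. By (W2), the class of $\alpha(x)$ in $\gr^W_{2d}\rH^{2d-1}(U)$ is $\theta(x)|_U = \rho^*\theta'(x)$. Proposition~\ref{prop:key} says that this class is a sum of Gysin images. Lemma~\ref{lem:projector} then gives
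\[
\theta'(x) = \Pi\rho^*\theta'(x) = 0 \quad \text{in } \gr^W_{2d}\rH^{2d-1}(X_n).
\]
The map $\theta'$ is injective and $\gr^W$ is exact, so $x = 0$. Therefore $r$ embeds $\Xi_0$ in $N^d_{2,n}$. \qed

\section{Proof of Theorem~\ref{thm:all} via gluing} \label{sec:proof2}

By (P3), the rings $Q_{g,n}$ have pushforwards and pullbacks which are compatible with those in cohomology. They also have integrals, defined through cohomology. For a stable graph $\Gamma$, let $Q_\Gamma$ be the tensor product of the rings attached to its vertices. The {\bf type} of a separating edge is the genus and set of markings of each of its two sides.

\begin{lemma} \label{lem:excess}
Let $\Gamma$ be a stable tree with $n \ge 1$ legs and genus $g$. Suppose that for each edge, either both sides have markings, or one side has no markings and has genus greater than $g/2$. Then for $y \in Q_\Gamma$,
\[
\xi_\Gamma^* \xi_{\Gamma *}\, y = y \prod_{\{h,h'\} \in e(\Gamma)} (-\psi_h - \psi_{h'}).
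\]
\end{lemma}

\begin{proof}
The left side is a sum over the graphs with two contractions to $\Gamma$ such that no edge is contracted by both \cite[Appendix A]{GP}. The right side is the term in which the two contractions agree. There are no other terms if no stable graph has two distinct edges with the type of a given edge of $\Gamma$.

Suppose that a stable graph has two such edges. They cut it into a chain of three pieces. If both sides of the type have markings, then the middle piece has genus $0$ and no markings, which contradicts stability. In the second case, the two unmarked sides are nested or disjoint. If they are nested, we get the same contradiction. If they are disjoint, the total genus exceeds $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We start from $N_{2,14} \ne 0$ and apply three operations.

(1) {\it If $N_{g,n} \ne 0$, then $N_{g,n+1} \ne 0$.} For the forgetful map $f$, we have $f_*(\psi_{n+1} f^* z) = (2g-2+n)z$. So $f^*$ is injective.

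(2) {\it We have $N_{2+k,14} \ne 0$ for $k \ge 1$.} Take $0 \ne z \in N_{2,14}$, and let $\xi \colon \Mbar_{2,14} \times \Mbar_{k,2} \to \Mbar_{2+k,14}$ be the gluing map. Let $\psi$ and $\psi'$ be the classes at the node on the two factors, and let $D$ be the dimension of the second factor. Put
\[
y = \xi_*(z \otimes \psi'^{D-1}) \in N_{2+k,14}.
\]
By Lemma~\ref{lem:excess}, $\xi^* y = -\psi z \otimes \psi'^{D-1} - z \otimes \psi'^D$. Integrating over the second factor gives $-cz$, where $c = \int \psi'^D = 1/(24^k k!)$. Hence $y \ne 0$.

(3) {\it If $N_{h,m+1} \ne 0$ and $k>h$, then $N_{h+k,m} \ne 0$.} Use the same construction with $\xi \colon \Mbar_{h,m+1} \times \Mbar_{k,1} \to \Mbar_{h+k,m}$. If $m \ge 1$, then Lemma~\ref{lem:excess} applies and the calculation is unchanged. If $m=0$, there is one more term in $\xi^* y$. It comes from the chain with genera $h$, $k-h$, $h$, where the two contractions keep different edges. In this term $z$ sits on a vertex of the second factor. Since $z$ vanishes in cohomology, the integral over that factor is zero. So again $y \ne 0$.

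The first statement follows from (2) and (1). Applying (3) fourteen times gives $N_{g,0} \ne 0$ for all $g \ge 3 \cdot 2^{14} - 1$, and then (1) gives the second statement.
\end{proof}

\section{Complements} \label{sec:complements}

\subsection{Chow version} \label{sec:chow}

Fix $0 \ne z \in N^9_{2,14}$, and let $Z \in \CH^9(\Mbar_{2,14})$ be its image. Either $Z = 0$, and Pixton's conjecture for Chow rings fails on $\Mbar_{2,14}$, or $Z \ne 0$, and the cycle class map is not injective on the tautological ring. The next result says that the conjecture for Chow rings fails as soon as some exterior power of $Z$ vanishes.

\begin{theorem} \label{thm:chow}
Suppose that $Z^{\times m} = 0$ in $\CH^*((\Mbar_{2,14})^m)$ for some $m \ge 1$. Then the map $Q^{10m}_{2m,13m+3} \to \rR^{10m}(\Mbar_{2m,13m+3})$ is not injective.
\end{theorem}

\begin{proof}
Attach $m$ curves of genus $2$ to a rational curve that carries three further markings. This gives
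\[
\xi \colon (\Mbar_{2,14})^m \times \Mbar_{0,m+3} \to \Mbar_{2m,13m+3}.
\]
The element $y = \xi_*(z^{\otimes m} \otimes 1)$ has degree $10m$ and vanishes in the Chow ring. By Lemma~\ref{lem:excess},
\[
\xi^* y = (z^{\otimes m} \otimes 1) \prod_{i=1}^m (-\psi_i - \psi_i'),
\]
where the $\psi'_i$ are on the last factor. That factor has dimension $m$, and $\int \psi'_1 \cdots \psi'_m = m!$. Integrating over it gives $(-1)^m m!\, z^{\otimes m}$, which is nonzero in $Q_{2,14}^{\otimes m}$. So $y \ne 0$.
\end{proof}

Each of two well-known conjectures supplies the hypothesis. Choose a smooth projective variety $Y$ over $\overline{\bQ}$ with a generically finite surjection to $\Mbar_{2,14}$. Pullback to $Y^m$ is injective on Chow groups, and the pullback of $Z$ is a homologically trivial cycle defined over $\overline{\bQ}$.

\begin{enumerate}
\item Voevodsky \cite{voevodsky} conjectured that every numerically trivial cycle on a smooth projective variety has a vanishing exterior power. This gives $Z^{\times m} = 0$ for some $m$.
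\item Beilinson and Bloch conjectured that the Abel--Jacobi map is injective, up to torsion, on homologically trivial cycles of smooth projective varieties over $\overline{\bQ}$ (see \cite{beilinson}). A product of two homologically trivial cycles has trivial Abel--Jacobi invariant. This gives $Z \times Z = 0$.
\end{enumerate}
So Pixton's conjecture for Chow rings contradicts the first conjecture, and its case $(g,n) = (4,29)$ contradicts the second.

\begin{remark}
We expect that $Z \ne 0$ for the relations of Example~\ref{eg:first}, but we have not proved this. The Abel--Jacobi invariant of $Z$ should be the extension of $\bQ(-9)$ by the motive of $\Delta E_6$ that occurs in $\rH^3(\cA_2; \bV_{7,7})$. Extensions of this kind were studied by Anderson and Harder in connection with central derivatives of $L$-functions \cite{harder1}.
\end{remark}

\subsection{Comparison with known relations}

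Getzler's relation comes from a class on the fibers of $\cM_{1,4} \to \cM_{1,1}$ whose weight exceeds its degree by $1$. For $\dim V = 2g$, Sam's formula \cite{sam} shows that the corresponding part of the homology of $\fH_V(E)$ has exactly one $\Sp(V)$-invariant summand, namely $\Sym^{2g+2}(E) \subset \rH_{2g+1}$. The symmetric group $\fS_{2g+2}$ acts trivially on its multilinear part, so the obstruction of Lemma~\ref{lem:basic} does not arise.

The relations of Theorem~\ref{thm:main} use the base as well as the fiber. On the fiber they use only the traceless tensors, which form the simplest part of Sam's formula. The excess weight comes from the boundary of $\cA_2$, where the same family of Lie algebras appears with nontrivial coefficients. Those coefficients can have arbitrarily large highest weight, and this produces representations of the symmetric group with too many rows to occur among Pixton's basic elements.

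\end{document}
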